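\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{procedure}[theorem]{Procedure}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\core}{core}
\newcommand{\dv}{\operatorname{\mathbf{dim}}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\bj}{\mathbf j}
\newcommand{\eps}{\varepsilon}

\title{The word problem in Artin groups: polynomial time in general, and the
exact range of rewriting to geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every Artin group of finite rank has word problem soluble in time
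$O(n^5)$. The algorithm uses piecewise linear rules on integers to follow a
categorical action whose faithfulness was recently established by OpenAI.
We also show that length preserving rules on two generators, with free
reduction, take every word to a geodesic precisely when the Coxeter diagram has
no $A_3$, $B_3$ or $H_3$ subdiagram, and that they then do so in quadratic time.
This corrects a theorem of Blasco-Garc\'ia, Cumplido, Holt, Morris-Wright and
Rees, which allows $H_3$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

We prove two theorems. The first makes no assumption on the Coxeter diagram.

\begin{theorem}\label{thm:main}
Let $G$ be any Artin group, with finite standard generating set $S$. Whether a
word of length $n$ represents the identity of $G$ can be decided using $O(n^4)$
additions, subtractions and comparisons of $O(n)$-bit integers, and hence in
time $O(n^5)$. The same holds for membership in the subgroup generated by any
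given subset of $S$.
\end{theorem}

A \emph{two-generator move} replaces a subword that involves only two of the
standard generators by a word of the same length, in the same two generators,
that represents the same element.

\begin{theorem}\label{thm:geo}
For $G$ as above, the following are equivalent.
\begin{itemize}
\item[(i)] The Coxeter diagram has no $A_3$, $B_3$ or $H_3$ subdiagram; that is,
there are no $a,b,c\in S$ with $m_{ab}=3$, $m_{ac}=2$ and $m_{bc}\in\{3,4,5\}$.
\item[(ii)] Any two geodesic words for the same element are connected by
two-generator moves.
\item[(iii)] Every word can be taken to a geodesic by two-generator moves and
free reductions.
\end{itemize}
When these conditions hold, the reduction in (iii) can be done in quadratic time.
\end{theorem}

The groups satisfying (i) are the \emph{locally reducible} groups of Charney
\cite{Charney}. Quadratic time rewriting to geodesics was obtained for large and
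sufficiently large type in \cite{HR12,HR13}, and for diagrams with no label $3$
in \cite{BCMW}. Theorem 1.1 of \cite{BCHMR} asserts it, together with (ii), for
all diagrams without $A_3$ or $B_3$ subdiagrams. Example~\ref{eg:stuck} shows
that (ii) is false for $H_3$, and Example~\ref{eg:G2} gives a reduction that the
procedure of \cite{BCHMR} misses in type $\widetilde G_2$. We therefore use no
result of that article, although our Procedure~\ref{proc:expose} follows the
right-to-left search of \cite{BCMW,BCHMR} in outline. Vernitski \cite{Vernitski}
has recently shown that, in the braid groups, length non-increasing moves on a
bounded number of strands cannot even remove all trivial words. So a general
algorithm needs a different method.

The word problem for arbitrary Artin groups was shown to be decidable in the
preprint \cite{OAI}, with no bound on its complexity. That algorithm applies
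Gaussian elimination to a complex of projective modules, on which $G$ acts by
twists as in \cite{KhS,HL}, and the complex can have exponential size. We take
from \cite{OAI} the description of the stabiliser of this complex, stated as
Theorem~\ref{thm:OAI} below; Theorem~\ref{thm:main} depends on that result,
while Theorem~\ref{thm:geo} does not. Our contribution is to avoid writing the
complex down. Its layers are \emph{rigid}, and this forces the ranks that occur
in the elimination to be piecewise linear functions of $O(n^2)$ integers.

These integers play the role of Dynnikov's coordinates for braids
\cite{Dynnikov}. They are the string parameters of crystal theory, and the rules
that we derive for them are modelled on \cite{KS,BK} and on Park's braid group
action on extended crystals \cite{Park}. We prove the rules directly, so no
crystal theory is needed.

Theorem~\ref{thm:main} gives neither a quadratic bound nor geodesics. We do not
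know whether its exponent can be lowered to $2$. Nor do we know whether
geodesics can be found in polynomial time, by some other method, when (i) fails.

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:layers} develops the
rules for layers, which are collected in Procedure~\ref{proc:layers}. In
Section~\ref{sec:descents} we describe the Cayley graph of a locally reducible
group, and in Section~\ref{sec:expose} we use that description to justify the
linear time Procedure~\ref{proc:expose}. The two theorems are deduced in
Section~\ref{sec:proofs}. First we give the example that limits the range of
Theorem~\ref{thm:geo}.

\begin{example}\label{eg:stuck}
Let $m_{ab}=3$ and $m_{ac}=2$, and let $q=2,3,5$ according as $m_{bc}=3,4,5$. Put
\[ u:=b(acb)^{q-1},\qquad v:=b\,a^2b^2\cdot ac^{-1}\cdot b^{-2}c^{-2}b^{-1}. \]
The word $uac=(bac)^q$ is a reduced expression for the longest element of the
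Coxeter group on $\{a,b,c\}$. So it represents the Garside element $\Delta$,
conjugation by which permutes $a,b,c$ \cite{BS}. Hence
$uvu^{-1}=\Delta(ac)^{-1}v(ac)\Delta^{-1}$ has a representative of length
$|v|+4$. Since $|u|\ge4$, the word $uvu^{-1}$ is not geodesic. But we shall see
in Section~\ref{sec:proofs} that no sequence of two-generator moves leads from
it to a free reduction. Every rule of \cite{BCHMR} is a composite of such moves.
\end{example}

\section{Notation}\label{sec:notation}

We assume that $|S|\geq2$. A \emph{letter} is an element of $S\cup S^{-1}$, and
the \emph{name} of $s^{\pm1}$ is $s$. A \emph{syllable} of a word is a maximal
subword that is a power of one letter. We write ${}_m(s,t)$ for the string
$sts\cdots$ of length $m$, so the defining relations of $G$ are
${}_{m_{st}}(s,t)={}_{m_{st}}(t,s)$ for $m_{st}<\infty$. We say that $s$
\emph{commutes} with $t$ only when $s\neq t$ and $m_{st}=2$.

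For $X\subseteq S$, the subgroup $G_X$ generated by $X$ is the Artin group on $X$
\cite{vdL}. The length of a geodesic word for $g$ is written $|g|$. The relators
have even length, so $|gx|=|g|\pm1$ for each letter $x$. If $|gx|<|g|$, we call
the name of $x$ a \emph{descent} of $g$, and of any geodesic word for $g$.

Implied constants depend on $G$. In Theorem~\ref{thm:main} time means bit
operations. In Theorem~\ref{thm:geo}, operations on pointers and on integers
bounded by the length of the input have unit cost.

\section{Layers, strings and twists}\label{sec:layers}

\subsection{The categorical action}

Let $I$ be a finite set, and $(a_{ij})_{i,j\in I}$ a symmetric matrix of
non-negative integers with $a_{ii}=0$. By a \emph{zigzag algebra} we mean a
graded algebra $Z=Z^0\oplus Z^1\oplus Z^2$ over a field such that
\begin{itemize}
\item $Z^0$ has a basis of orthogonal idempotents $e_i$ ($i\in I$), with
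$\dim e_iZ^1e_j=a_{ij}$ and $\dim e_iZ^2e_j=\delta_{ij}$;
\item there is a linear form $\operatorname{tr}$, vanishing on $Z^0\oplus Z^1$,
for which the pairing $\operatorname{tr}(xy)$ is symmetric and non-degenerate.
\end{itemize}
Let $\cK$ be the homotopy category of bounded cochain complexes of finitely
generated graded projective $Z$-modules, and put $P_i:=Ze_i$. The shift
$\langle1\rangle$ raises internal degrees, the shift $[1]$ lowers cochain
degrees, and $\{1\}:=\langle1\rangle[1]$. We define
\[ \Ext^k(E,E'):=\bigoplus_{d\in\mathbb Z}\Hom_{\cK}(E,E'\{d\}[k]). \]
The trace gives $\Hom(E,E')^*\cong\Hom(E',E\langle-2\rangle)$, and so
\begin{equation}\label{eq:ext}
\Ext^k(P_i,P_j)=e_iZ^ke_j,\qquad \dim\Ext^k(E,E')=\dim\Ext^{2-k}(E',E).
\end{equation}
The \emph{twist} $T_i$ sends $E$ to the cone of the evaluation map
$P_i\otimes e_iE\to E$. It is an autoequivalence of $\cK$ that commutes with the
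shifts.

The next statement is the equality written $H(S,1)=A_X$ in
\cite[Section 1.2]{OAI}, for the algebra and action constructed in
\cite[Section 2]{OAI}.

\begin{theorem}[\cite{OAI}]\label{thm:OAI}
For every Artin group $G$ of finite rank and every $X\subseteq S$, there are a
zigzag algebra $Z$ and disjoint subsets $I_0$ and $I_s$ $(s\in S)$ of $I$ with the
following properties. The twists $T_i$ with $i\in I_s$ commute, and
$s\mapsto\prod_{i\in I_s}T_i$ defines an action of $G$ on the isomorphism classes
of objects of $\cK$. An element $g$ lies in $G_X$ if and only if $gP_f\cong P_f$
for all $f\in I_0$.
\end{theorem}

Our algorithm uses only these subsets and the matrix $(a_{ij})$, which are given
explicitly in \cite{OAI}.

Every object $E$ of $\cK$ is isomorphic to a complex whose differential has
entries in $Z^1\oplus Z^2$. Give a summand $P_i\langle a\rangle$ in cochain degree
$b$ the \emph{level} $a+b$. Entries in $Z^1$ preserve levels and entries in $Z^2$
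lower them, so the summands of level at most $k$ form a subcomplex $E_{\le k}$,
with quotient $E_{>k}$. These are the truncations of a bounded t-structure, the
standard linear one (see \cite{LQ,HL}). Its heart $\cH$ is an abelian category of
finite length, stable under $\{\pm1\}$, whose simple objects are the $P_i\{d\}$.
The cohomology objects $H^k(E)\in\cH$ are the \emph{layers} of $E$.

For $M\in\cH$ we write $\dv M=\sum_i d_i\alpha_i\in\mathbb Z^I$, where $d_i$
counts the composition factors of the form $P_i\{d\}$. We put
$(\alpha_i,\dv M):=2d_i-\sum_ja_{ij}d_j$.

Call a direct sum of objects $P_i\{d\}$ \emph{$i$-semisimple}. Since $a_{ii}=0$,
an extension of $i$-semisimple objects is $i$-semisimple. Let $\soc_iM$ be the
largest $i$-semisimple subobject of $M$, and let $\rad_iM$ be the smallest
subobject with $i$-semisimple quotient. Let $\eps_i^*(M)$ and $\eps_i(M)$ be the
lengths of $\soc_iM$ and $M/\rad_iM$. By \eqref{eq:ext} these are the dimensions
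of $\Ext^0(P_i,M)$ and $\Ext^2(P_i,M)$. The Euler characteristic of
$\Ext^*(P_i,M)$ is additive in $M$, so it equals $(\alpha_i,\dv M)$, and
\begin{equation}\label{eq:euler}
\dim\Ext^1(P_i,M)=\eps_i(M)+\eps_i^*(M)-(\alpha_i,\dv M).
\end{equation}

\subsection{Rigid objects and their strings}

An object $E$ is \emph{rigid} if $\Ext^1(E,E)=0$. Each $P_i$ is rigid, and twists
preserve rigidity. The following is a form of Mukai's lemma; compare
\cite[Lemma 2.7]{HMS}.

\begin{lemma}\label{lem:mukai}
If $U\to E\to V\to U[1]$ is a triangle with $E$ rigid and $\Ext^0(U,V)=0$, then
$U$ and $V$ are rigid. In particular, the layers of a rigid object are rigid.
\end{lemma}
\begin{proof}
We suppress the shifts $\{d\}$. Let $\phi\colon U\to U[1]$. By \eqref{eq:ext} we
have $\Ext^2(V,U)=0$, so $\phi$ extends to $\psi\colon E\to U[1]$. The composite of
$\psi$ with $U[1]\to E[1]$ is zero, so $\psi$ factors through $V\to U[1]$. Hence
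$\phi$ factors through a map $U\to V$, and is zero. The argument for $V$ is dual.
For the last statement, apply this repeatedly to truncation triangles.
\end{proof}

\begin{lemma}\label{lem:local}
Let $M\in\cH$ be rigid, and put $R:=\rad_iM$ and $Q:=M/\soc_jM$. Then $R$ and $Q$
are rigid, $\rad_iQ\cong R/\soc_jR$, and
\[ \eps_j^*(M)=\eps_j^*(R)+c,\qquad \eps_i(M)=\eps_i(Q)+c. \]
Here $c=0$ if $i\ne j$, while if $i=j$ then
\begin{align*}
c&=\max\{0,\ (\alpha_i,\dv M)-\eps_i(M)-\eps_i^*(R)\}\\
 &=\max\{0,\ (\alpha_i,\dv M)-\eps_i^*(M)-\eps_i(Q)\}.
\end{align*}
\end{lemma}
\begin{proof}
We have $\Ext^0(R,M/R)=0=\Ext^0(\soc_jM,Q)$, so $R$ and $Q$ are rigid by
Lemma~\ref{lem:mukai}. Now $\soc_jR=R\cap\soc_jM$, and $\rad_iQ$ is the image of
$R$ in $Q$. This gives the isomorphism and the two equations, with $c$ equal to
the length of the image of $\soc_jM$ in $M/R$. That image is zero if $i\neq j$.

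Let $i=j$ and $e:=\dim\Ext^1(P_i,M)$. If $c>0$, then some simple subobject
$P_i\{d\}$ of $M$ embeds in the semisimple object $M/R$. It is then a direct
summand of $M$, and rigidity gives $e=0$. So in all cases $c=\max\{0,c-e\}$, and
the two formulae follow from \eqref{eq:euler}.
\end{proof}

We define $\core_iM:=\rad_i(M/\soc_iM)$. By the lemma, it can also be obtained by
performing the two operations in the other order.

\begin{definition}[Strings]
Let $\bj=j_1\cdots j_\ell$ be a word over $I$, and $M\in\cH$. Put $R_0=Q_0:=M$,
$R_a:=\rad_{j_a}R_{a-1}$ and $Q_a:=Q_{a-1}/\soc_{j_a}Q_{a-1}$. The \emph{top
string} of $M$ along $\bj$ is the sequence $(\eps_{j_a}(R_{a-1}))_{a}$, and it is
\emph{complete} if $R_\ell=0$. The \emph{socle string} is
$(\eps^*_{j_a}(Q_{a-1}))_{a}$, and it is \emph{complete} if $Q_\ell=0$.

We say that $M$ has \emph{type} $\bj$ if it has a filtration
$M=F_0\supseteq\dots\supseteq F_\ell=0$ in which each $F_{a-1}/F_a$ is
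$j_a$-semisimple (possibly zero).
\end{definition}

If $M$ has type $\bj$, then so does every subquotient of $M$. Also
$R_a\subseteq F_a$ by induction, so the top string along $\bj$ is complete.
Dually, the socle string along the reverse of $\bj$ is complete.

\begin{lemma}\label{lem:convert}
Suppose we are given a complete top string, of length $\ell$, of a rigid object
$M\in\cH$. For any $j$ we can compute $\eps_j^*(M)$, and the top string of
$M/\soc_jM$ along the same word, in $O(\ell)$ arithmetic operations. Hence we can
compute the socle string of $M$ along any word of length $\ell'$ in
$O(\ell\ell')$ operations. The dual statements hold for a complete socle string.
\end{lemma}
\begin{proof}
All the $R_a$ are rigid, and their dimension vectors are partial sums of the
given string. Start from $\eps_j^*(R_\ell)=0$, and apply Lemma~\ref{lem:local} to
$R_{a-1}$ for $a=\ell,\dots,1$. The first formula for $c$ involves only known
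quantities. It yields $\eps_j^*(R_{a-1})$ and
$\eps_{j_a}(R_{a-1}/\soc_jR_{a-1})$. By the isomorphism in that lemma, the latter
numbers form the top string of $M/\soc_jM$. This string is complete and
$M/\soc_jM$ is rigid, so the computation can be repeated. The dual statements use
the second formula for $c$.
\end{proof}

\subsection{The effect of a twist}

The next lemma describes the familiar reflection functors (compare \cite{BK})
one layer at a time. Layers are also the basic tool of \cite{OAI}.

\begin{lemma}\label{lem:twist}
Let $E\in\cK$, $M_k:=H^k(E)$ and $M_k':=H^k(T_iE)$. Then
\begin{itemize}
\item[(i)] $\core_iM_k'\cong\core_iM_k$;
\item[(ii)] $\eps_i^*(M_k')=\eps_i(M_{k-1})$;
\item[(iii)] $\dv M_k'=\dv M_k+
\bigl(\eps_i(M_k)+\eps_i(M_{k-1})-(\alpha_i,\dv M_k)\bigr)\alpha_i$.
\end{itemize}
For the layers $M_k'$ of $T_i^{-1}E$, the same statements hold with $\eps_i$ and
$\eps_i^*$ interchanged and with $k+1$ in place of $k-1$.
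\end{lemma}
\begin{proof}
First let $M\in\cH$. The twist gives a triangle
$V_0\oplus V_1[-1]\oplus V_2[-2]\to M\to T_iM$. Here $V_r$ is $i$-semisimple of
length $\dim\Ext^r(P_i,M)$, and $V_0$ maps isomorphically onto $\soc_iM$. By the
long exact sequence, $T_iM$ has layers only in degrees $0$ and $1$, we have
$H^1(T_iM)\cong V_2$, and there is an exact sequence
\begin{equation}\label{eq:H0}
0\to M/\soc_iM\to H^0(T_iM)\to V_1\to0.
\end{equation}
Taking $M=P_i$ shows that $T_i(P_i[1])$ has the form $P_i\{d\}$. So, for any
$M\in\cH$,
\[ \Ext^0(P_i,H^0(T_iM))\cong\Ext^0(P_i,T_iM)\cong\Ext^{-1}(P_i,M)=0. \]

It follows that $T_iE_{\le k-1}$ has no layers above degree $k$, and that its
$k$-th layer is $H^1(T_iM_{k-1})$. Similarly $T_iE_{>k-1}$ has no layers below
degree $k$, and its $k$-th layer is $H^0(T_iM_k)$. So there is an exact sequence
\[ 0\to H^1(T_iM_{k-1})\to M_k'\to H^0(T_iM_k)\to0. \]
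The left-hand term is $i$-semisimple of length $\eps_i(M_{k-1})$, and the
right-hand term has no non-zero $i$-semisimple subobject. So the left-hand term
is $\soc_iM_k'$, which proves (ii). Since $V_1$ is $i$-semisimple, the first two
terms of \eqref{eq:H0} have the same $\rad_i$, which proves (i). Counting lengths
with \eqref{eq:euler} gives (iii). For the last statement, apply (i)--(iii) to
$T_i^{-1}E$ and solve for its invariants.
\end{proof}

\begin{procedure}\label{proc:layers}
Follow a sequence of twists.

\smallskip\noindent
{\bf Input:} $f\in I$, and functors $T_{i_1}^{\pm1},\dots,T_{i_N}^{\pm1}$, to be
applied to $P_f$ in that order.\\
{\bf Output:} The dimension vectors of the layers of the resulting object.

\smallskip\noindent
We store a palindrome $\bj$ such that every layer $M_k$ of the current object has
type $\bj$, together with the top strings of the non-zero layers along $\bj$.
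Initially $\bj=f$, and the only non-zero layer is $M_0$, with string $(1)$. To
apply $T_i^{\pm1}$, perform each of the following steps for all $k$.

\smallskip\noindent
{\bf Step 1:} Using Lemma~\ref{lem:convert}, compute $\dv M_k$, $\eps_i(M_k)$,
$\eps_i^*(M_k)$, and both strings of $C_k:=\core_iM_k$ along $\bj$.

\smallskip\noindent
{\bf Step 2:} Using Lemma~\ref{lem:twist}, compute $\dv M_k'$. Compute also
$y:=\eps_i^*(M_k')$ in the case of $T_i$, or $y:=\eps_i(M_k')$ in the case of
$T_i^{-1}$. Define $z$ by $\dv M_k'=\dv C_k+(y+z)\alpha_i$.

\smallskip\noindent
{\bf Step 3 for $T_i$:} Prefix $z$ to the top string of $C_k$, to get the top
string of $M_k'/\soc_iM_k'$ along $i\bj$. Convert this to the socle string along
$\bj i$. Prefix $y$, to get the socle string of $M_k'$ along $i\bj i$. Convert
this to the top string along $i\bj i$.

\smallskip\noindent
{\bf Step 3 for $T_i^{-1}$:} Prefix $z$ to the socle string of $C_k$, to get the
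socle string of $\rad_iM_k'$ along $i\bj$. Convert this to the top string along
$\bj i$. Prefix $y$, to get the top string of $M_k'$ along $i\bj i$.

\smallskip\noindent
Then replace $\bj$ by $i\bj i$.
\end{procedure}

\begin{proposition}\label{prop:layers}
Procedure~\ref{proc:layers} is correct. It uses $O(N^4)$ additions, subtractions
and comparisons of $O(N)$-bit integers.
\end{proposition}
\begin{proof}
The current object is always rigid. By Lemmas~\ref{lem:mukai}
and~\ref{lem:local}, so is every object whose string is computed. The object
$C_k$ is a subquotient of $M_k$, so it has type $\bj$, and it is the core of
$M_k'$ by Lemma~\ref{lem:twist}(i). Hence $M_k'/\soc_iM_k'$, $\rad_iM_k'$ and $M_k'$
have types $i\bj$, $\bj i$ and $i\bj i$ respectively. So every string that we
convert is complete, and Lemma~\ref{lem:convert} applies.

Throughout, $\bj$ has length at most $2N+1$, and $M_k=0$ for $|k|>N$. So each
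twist needs $O(N)$ conversions, each costing $O(N^2)$ operations. By
Lemma~\ref{lem:twist}(iii), a twist multiplies the total length of the layers by
at most a constant. Every integer that occurs is bounded by a constant multiple
of such a total length, and so has $O(N)$ bits.
\end{proof}

\section{Descents in locally reducible groups}\label{sec:descents}

In this section and the next, $G$ satisfies condition (i) of
Theorem~\ref{thm:geo}.

\subsection{Two generators}

Let $X=\{s,t\}$ and $m=m_{st}$. For a word $w$ over $X$, let $p(w)$ and $n(w)$ be
the greatest lengths of a positive and of a negative alternating subword, each
capped at $m$. We use the following criterion of Mairesse and Math\'eus
\cite[Proposition 4.3]{MM}, which is elementary for $m=2$ and $m=\infty$.
\begin{quote}
A freely reduced word $w$ is geodesic in $G_X$ if and only if $p(w)+n(w)\le m$.
It is the only geodesic for its element if and only if $p(w)+n(w)<m$.
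\end{quote}

Let $m<\infty$ and $\Delta={}_m(s,t)$, and let $\delta$ be the permutation of the
letters given by conjugation by $\Delta$. Let $\mu$ and $\nu$ be alternating words
of opposite signs with $|\mu|+|\nu|=m$, where $\mu$ is non-empty and has sign
$\eta=\pm1$. Then $\mu=\mu^*\Delta^{\eta}$ and $\nu=\Delta^{-\eta}\nu^*$ in $G_X$,
for alternating words $\mu^*$ and $\nu^*$ of lengths $|\nu|$ and $|\mu|$. Following
\cite{HR12}, we call the two-generator move
$\mu\xi\nu\to\mu^*\delta(\xi)\nu^*$ a \emph{$\tau$-move}.

\begin{lemma}\label{lem:dihedral}
Let $w$ be a geodesic word in $G_X$, representing $u$.
\begin{itemize}
\item[(a)] At most one of $us$, $us^{-1}$ is shorter than $u$.
\item[(b)] If $s$ and $t$ are both descents of $u$, then $m<\infty$ and $w$ has at
least $m$ syllables.
\item[(c)] If $w=w's^{\pm1}$ and $t$ is a descent of $w$, then $t$ is a descent
of $w'$.
\item[(d)] If $w$ begins with the letter $x$, then $xw$ is geodesic and has the
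same descents as $w$.
\item[(e)] If $w$ ends in $s^{\pm1}$ and has descent $t$, then one $\tau$-move
makes it end in $t^{\pm1}$.
\item[(f)] If $m=3$ and $u=s^it^js^k$, then $w$ has at most seven syllables.
\end{itemize}
Descents, and the move in (e), can be computed in time linear in the number of
syllables.
\end{lemma}
\begin{proof}
Repeating the first or last letter of a word changes neither $p$ nor $n$. This
gives (a) and (d). In (b) the geodesic is not unique, so $p(w)+n(w)=m$; the
letters of the two alternating subwords then lie in $m$ different syllables.

For (c), let $w=w'x$, and let $y$ be a letter with name $t$ such that $wy$ is not
geodesic. Then $w'$ is non-empty, and we may assume that it ends in $x$. Every
alternating subword of $wy$ then occurs in $w'y$, so $w'y$ is not geodesic.

For (e), take $y$ as before, and suppose by symmetry that it is positive. Then
$p(w)+n(w)=m$ and $p(wy)=p(w)+1$, so $n(w)\ge1$. Thus $w$ has a suffix
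$\mu\xi\nu$, with $\mu$ negative of length $n(w)$ and $\nu y$ positive alternating
of length $p(w)+1$. The word $\nu^*$ ends in $y^{-1}$. (If $\nu$ is empty, we
choose the spelling of $\nu^*$ that does.)

By (a), (e) and induction on length, all geodesics for $u$ are connected by
$\tau$-moves. In (f) we may assume that the geodesic is not unique. Up to
reversing words and inverting all letters, $u$ is then $s^its^k$ or
$s^it^js^{-k}$, with $i,j,k>0$. In the first case consider $s^its^k$ together with
\[ s^{i-l}tst^ls^{k-1}\quad(1\le l\le i),\qquad
   s^{i-1}t^lsts^{k-l}\quad(1\le l\le k). \]
In the second case consider $s^it^js^{-k}$ together with
\[ s^{i-1}t^{-1}s^{j-1}t^{-l}\,st\,s^{l+1-k}\quad(0\le l<k). \]
Each list is closed under $\tau$-moves. In the first, these are composites of
braid relations. In the second, a move pairs the only positive alternating
subword of length $2$ with one of the $k$ negative letters. So the lists contain
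all the geodesics.
\end{proof}

\subsection{More than two generators}

We build the Cayley graph one sphere at a time. As in Garside's treatment of
positive braids \cite{Garside}, the only thing to check is a condition on triples
of generators.

\begin{definition}[Models]\label{def:model}
A \emph{model of radius $n$} is a graph with directed edges labelled by $S$, in
which each vertex $g$ has a \emph{height} $\ell(g)\in\{0,\dots,n\}$, subject to
the following conditions. Exactly one vertex has height $0$, and every other
vertex has a lower neighbour. For each two-element subset $X$ of $S$, every
component of the subgraph formed by all vertices and the $X$-labelled edges is a
copy of a ball in the Cayley graph of $G_X$. If $h$ is its centre, then its
radius is $n-\ell(h)$, and $\ell(hu)=\ell(h)+|u|$ for each $u$ in the ball.
\end{definition}

We write $g=g^Xg_X$, where $g^X$ is the centre of the $X$-component of $g$ and
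$g_X\in G_X$. The \emph{descents} of $g$ are the labels of the edges leading down
from $g$. By Lemma~\ref{lem:dihedral}(a) there is one such edge for each descent.
Let $\pi_sg$ be the vertex reached by following $s$-edges down from $g$ for as
long as possible. We say that $g$ \emph{admits} a sequence $s_1\cdots s_k$ of
generators if $k=0$, or if $s_1$ is a descent of $g$ and $\pi_{s_1}g$ admits
$s_2\cdots s_k$. The following rules hold in any model.
\begin{itemize}
\item[(R1)] If $s\neq t$ are descents of $g$, then $m_{st}<\infty$, and $g$ admits
${}_{m_{st}}(s,t)$ and ${}_{m_{st}}(t,s)$.
\item[(R2)] If $m_{st}=2$, then $\pi_s\pi_t=\pi_t\pi_s$, and $t$-edges lead down
from both ends of an $s$-edge or from neither. If the name of a letter $x$
commutes with both elements of $X$, then $(gx)^X=g^Xx$ and $(gx)_X=g_X$ whenever
$gx$ is defined.
\item[(R3)] A descent $t$ of $g$ is a descent of every vertex reached from $g$ by
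a downward path with no label $t$.
\end{itemize}
Indeed, (R1) and (R3) come from Lemma~\ref{lem:dihedral}(b) and (c). For (R2), the
components of a commuting pair are balls in $\mathbb Z^2$, so a downward $X$-path
from one of $g$, $gx$ has a parallel path from the other.

\begin{lemma}\label{lem:three}
Let $r,s,t$ be distinct generators such that $m_{st}>2$ and $r$ fails to commute
with at least one of $s,t$. Let $g$ be a vertex of a model, with descent $r$.
\begin{itemize}
\item[(i)] If $m_{rs}>2$, then $g$ does not admit both $rs$ and $ts$.
\item[(ii)] If $g$ admits $st$, then either $m_{rs}=2$, or $m_{rs}=3$ and $m_{rt}=2$.
\item[(iii)] If $g$ admits $sts$, then $m_{rs}=2$ and $m_{rt}=3$, so $m_{st}\ge6$.
\item[(iv)] The vertex $g$ does not admit $stst$.
\item[(v)] At most one of $s,t$ is a descent of $g$.
\end{itemize}
\end{lemma}
\begin{proof}
We exclude configurations by showing that they would recur at a lower vertex. We
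use (R1) and (R2) without comment.

Suppose first that no two of $r,s,t$ commute. If $g$ admits $r$ and $st$, then
$\pi_sg$ admits $t$ and $rs$, which is the same configuration with the generators
permuted. So it never occurs, and all parts follow in this case.

Otherwise name the three generators $a,b,c$, with $m_{ac}=2$ and
$m_{ab},m_{bc}>2$. If one of $m_{ab},m_{bc}$ is $3$, then the other is at least $6$.

Suppose that $g$ admits $ab$ and $cb$. Then $\pi_ag$ has descents $b,c$, and
$\pi_cg$ has descents $a,b$. So $h:=\pi_b\pi_a\pi_cg$ admits ${}_{m_{ab}-2}(a,b)$
and ${}_{m_{bc}-2}(c,b)$. If both labels are at least $4$, then $h$ admits $ab$ and
$cb$. If, say, $m_{ab}=3$, then $h$ admits $a$ and $cbcb$. So $\pi_ch$ admits $a$
and $bcb$, and $\pi_b\pi_ch$ admits $ab$ and $cb$. This proves (i). It also shows
that no vertex admits $a$ and $bcb$, or $c$ and $bab$, since we could apply
$\pi_b$ to it.

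Next suppose that $m_{ab}\ge4$ and that $g$ admits $a$ and $bc$. Then
$\pi_a\pi_bg$ admits $c$ and ${}_{m_{ab}-2}(b,a)$. If $m_{bc}=3$, it admits $c$ and
$bab$, which was just excluded. If $m_{bc}\ge4$, we have the same configuration
with $a$ and $c$ interchanged. This proves (ii).

In (iii), the case $m_{rs}>2$ has been excluded. So $m_{rs}=2$, and (ii) applied
to $\pi_sg$, which admits $r$ and $ts$, gives $m_{rt}=3$. For (iv), apply (iii) to
both $g$ and $\pi_sg$. For (v), apply (iii) to both $sts$ and $tst$.
\end{proof}

\begin{proposition}\label{prop:model}
Every ball about $1$ in the Cayley graph of $G$ is a model, with $\ell(g)=|g|$.
\end{proposition}
\begin{proof}
A single vertex is a model of radius $0$. We extend a given model of radius $n$.
A \emph{stub} is a pair $(g,x)$, where $\ell(g)=n$ and $x$ is a letter for which
$gx$ is undefined. Two stubs $(g,y)$ and $(g',x)$ are \emph{matched} if the names
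of $x$ and $y$ form a two-element set $X$ with $g^X=g'^X$ and $g_Xy=g'_Xx$.

We claim that, if $(g,y)$ is matched with two different stubs $(g',x)$ and
$(g'',z)$, then these two are matched with each other. Let $r,s,t$ be the names
of $x,y,z$. They are distinct, by Lemma~\ref{lem:dihedral}(a). There are three
cases.

\emph{None of $r,s,t$ commutes with both of the others.} The element
$g_{\{r,s\}}y$ has two descents, so $\pi_sg$ admits ${}_{m_{rs}-1}(r,s)$. Likewise
it admits ${}_{m_{st}-1}(t,s)$. If $m_{rs},m_{st}>2$, this contradicts
Lemma~\ref{lem:three}(i). If, say, $m_{rs}=2$, then part (ii) of that lemma gives
$m_{rt}=3$. So $m_{st}\ge6$, contradicting part (iv).

\emph{$s$ commutes with $r$ and $t$.} Then $g'=gx^{-1}y$ and $g''=gz^{-1}y$. For
$X=\{r,t\}$, (R2) gives $g'^X=g^Xy=g''^X$ and $g'_Xx=g_X=g''_Xz$, as required.

\emph{$r$ commutes with $s$ and $t$} (the case of $t$ is symmetric). Then
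$g'=gx^{-1}y$. Put $X=\{s,t\}$. By (R2), the vertex $k:=g^Xx^{-1}g''_X$ has height
$n-1$ and satisfies $kx=g''$. Since $g''_Xz=g_Xy$, it also satisfies $kz=g'$. As
$x$ and $z$ commute, $(g',x)$ and $(g'',z)$ are matched.

So the stubs fall into classes of pairwise matched stubs. Add a vertex of height
$n+1$ for each class, and let $gx$ be the class of $(g,x)$. Fix a pair $X$. By
Lemma~\ref{lem:dihedral}(a), two stubs with names in $X$ lie in the same class if
and only if they belong to the same $X$-component and determine the same element
of $G_X$. So each old $X$-component grows into a ball of radius one larger, and
each remaining new vertex is an $X$-component of radius $0$. We have a model of
radius $n+1$.

In the union of these models, every letter can be read from every vertex, and
the relators label closed paths. So $G$ acts transitively on the vertices. Send
the vertex $o$ of height $0$ to $1\in G$ and, inductively, send the class of
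$(g,x)$ to the image of $g$ multiplied by $x$. This is well defined, by the
definition of matching, and it is inverse to the orbit map of $o$. So the union
is the Cayley graph, and height is distance from $1$.
\end{proof}

From now on we apply (R1)--(R3) and Lemma~\ref{lem:three} to elements of $G$, and
to the geodesic words that represent them.

\section{Making a descent visible}\label{sec:expose}

A word $v$ is \emph{visible} in a geodesic word $w$ if commutations transform $w$
into some $w'v$. To \emph{remove} $v$ is to replace $w$ by $w'$. A generator $s$ is
visible if $s$ or $s^{-1}$ is.

We store $w$ in a way similar to the pilings of \cite{CGW}. For each set
$\{s,t\}$ with $s=t$ or $m_{st}>2$, we keep the letters of $w$ that have those
names, as a stack of syllables. A power of $s$ is visible if and only if it lies
at the top of every stack involving $s$. So we can find, remove or put back a
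visible power in constant time.

The next lemma says that, if two syllables are hidden, then the later one can be
reached by looking at a bounded number of syllables.

\begin{lemma}\label{lem:hidden}
Let $w$ be a geodesic word that admits $bc$, where $m_{bc}>2$. Suppose that
neither $b$, nor $c$, nor any generator commuting with both is visible in $w$.
Then there is a generator $a$, with $m_{ab}=3$ and $m_{ac}=2$, for which the
following holds.

Remove in turn the longest visible $\{a,b\}$-word $v_1$, the longest visible power
of $c$, and the longest visible $\{a,b\}$-word $v_2$. Then $v_1$ has at most seven
syllables, and either
\begin{itemize}
\item[(1)] $b$ is a descent of $v_1$; or
\item[(2)] $v_2$ has at most seven syllables and equals a geodesic ending in a
letter $y$ with name $a$, and $b$ is a descent of $yv_1$.
\end{itemize}
\end{lemma}
\begin{proof}
References (i)--(v) are to Lemma~\ref{lem:three}.

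\smallskip\noindent
{\bf Finding $a$.} Write $w=w'\gamma$, where $\gamma$ is the longest suffix whose
letters commute with $b$. Then $b$ is a descent of $w'$, and the last letter of
$w'$ has a name $a\ne b$ with $m_{ab}>2$. Put $k:=\pi_bw'$. Then
$\pi_bw=k\gamma$, so $c$ is a descent of $k$ by (R3). Also $k$ admits
${}_{m_{ab}-1}(a,b)$.

Suppose for the moment that $a\ne c$. Then (ii) gives $m_{ac}=2$. If $m_{ab}\ge4$,
then (iii) gives $m_{ab}\ge6$, contradicting (iv). So $m_{ab}=3$ and $m_{bc}\ge6$,
and $k':=\pi_ak$ has descents $b$ and $c$.

We claim that, whether or not $a=c$, every letter of $\gamma$ commutes with $c$.
If not, let $\gamma_1z$ be the shortest prefix of $\gamma$ for which this fails,
and let $r$ be the name of $z$. By (R3), $k\gamma_1z$ has descents $r$ and $c$.

If $a=c$, then $w'\gamma_1$ has descents $b,c$, and so not $r$, by (v). Hence
$w'\gamma_1z$ admits both $rc$ and $bc$, contradicting (i).

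If $a\ne c$, then $r$ is not a descent of $k'$, by (v), and so not of $k\gamma_1$,
by (R3). Hence $k\gamma_1=\pi_r(k\gamma_1z)$ admits $cr$. Now $k\gamma_1$ is
obtained from $k'$ by appending letters that commute with $c$, so (R2) and (R3)
show that $\pi_ck'$ has descent $r$. It also admits $bcbc$, contradicting (iv).

The claim and the hypothesis on visible letters show that $\gamma$ is empty and
$a\neq c$. So $m_{ab}=3$, $m_{ac}=2$, $m_{bc}\ge6$, and $w$ admits $a$ and $bc$.

\smallskip\noindent
{\bf Four observations.} Put $X=\{a,b\}$, and call a generator \emph{inert} if it
commutes with $a$, $b$ and $c$.

(A) \emph{If $g$ admits $a$ and $bc$, then $g_X=b^ia^jb^l$ with $ijl\neq0$, and
$g^X$ admits $cbcbc$.} Indeed $\pi_a\pi_bg$ has descents $b$ and $c$. So
$\pi_b\pi_a\pi_bg$ admits $cbcbc$, and by (iv) it does not have descent $a$.

(B) \emph{If $c$ is a descent of $g$, then $g_X=b^ia^j$, where $i,j$ may be zero.}
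Indeed $g$ admits neither $ba$ nor $aba$, by (ii) and (iii).

(C) \emph{Let $f$ admit $bcbc$ or $cbcb$, and let $u$ be an $X$-word involving $a$,
with $|fu|=|f|+|u|$. Then each descent $r\notin\{a,b,c\}$ of $fu$ is inert.} By
(R3), $r$ is a descent of $f$, so it commutes with $b$ and $c$, by (iv). Let
$b^ix$ be the shortest prefix of $u$ that involves $a$. By (iv) and (R3), $a$ is
not a descent of $fb^i$. If $m_{ar}>2$, then $fb^ix$ admits $ara$, so
$\pi_r(fb^i)=(\pi_rf)b^i$ has descent $a$. Then so does $\pi_rf$, contradicting
(iv).

(D) \emph{If $f$ admits $a$ and $cbc$, then $\pi_af=f^X$, each descent of $f^X$
other than $c$ is inert, and $f^X$ does not admit $cbcbc$.} By (i), $f$ does not
admit $ab$, which gives the first statement. Observation (A) applies to
$g:=\pi_cf$. The element $\pi_cf^X=\pi_ag$ admits $ba$, so it has the form $g^Xu$
with $u$ involving $a$. Now (R3) and (C) give the second statement. Finally, if
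$f^X$ admits $cbcbc$, then $\pi_ag$ admits both $ba$ and $bcbc$. So
$f':=\pi_b\pi_ag$ admits $a$ and $cbc$, and $f'^X=g^X$ admits $cbcbc$. Thus $f'$ is
a shorter element with the same properties, and the third statement follows by
induction.

\smallskip\noindent
{\bf The three removals.} Let $w_1,w_2,w_3$ be the words that remain after the
three removals. None ends in an inert letter, since that letter would be visible
in $w$.

By (A), $(w_1)_Xv_1=w_X=b^ia^jb^l$. So $v_1$ has at most seven syllables, by
Lemma~\ref{lem:dihedral}(f). Freely reduced $X$-words with at most three syllables
are geodesic. Hence, if $(w_1)_X$ is a power of $b$, then (1) holds.

Suppose that it is not. The last letter of $w_1$ does not have name $a$ or $b$, so
by (A) and (C) it has name $c$. By (B), $(w_1)_X=b^{i'}y^{j'}$, where $y$ has name
$a$ and $j'>0$. Then $y^{j'}v_1=b^{i-i'}a^jb^l$ has descent $b$. So $yv_1$ has
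descent $b$, by Lemma~\ref{lem:dihedral}(d). Also $\pi_aw_1=w^Xb^{i'}$ admits
$cbcbc$: this is (A) if $i'=0$, and otherwise $\pi_aw_1$ has descents $b$ and $c$.

It follows that $w_2$ equals a geodesic ending in $y$, and that $\pi_aw_2$ admits
$cbcbc$ or $bcbc$. The last letter of $w_2$ does not have name $a$ or $c$, so by
(C) it has name $b$. By (v), $c$ is not a descent of $w_2$. So $\pi_aw_2$ admits
$bcbc$, and also $ba$. Hence (D) applies to $f:=\pi_b\pi_aw_2$. In particular
$(w_3)_Xv_2=(w_2)_X$ has a geodesic with three syllables, whose names are $a,b,a$.
So $v_2$ has at most seven syllables, and (2) holds provided that $(w_3)_X$ is a
power of $a$.

Suppose that it is not. The name of the last letter of $w_3$ is a descent of
$w_3^X=f^X$, by (R3), so it is $c$, by (D). By (B), $(w_3)_X$ begins with a
syllable $b^{i''}$. Then $f^Xb^{i''}$ has descents $b$ and $c$, so $f^X$ admits
$cbcbc$. This contradicts (D).
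\end{proof}

In case (1), a $\tau$-move on $v_1$ makes $b$ visible. In case (2), we make $v_2$
end in $y$, commute $y$ past the power of $c$, and apply a $\tau$-move to $yv_1$.

A \emph{local attempt} for a pair $\{s,t\}$ tries these two operations for both
orderings $(b,c)$ of the pair, and for every $a$ with $m_{ab}=3$ and $m_{ac}=2$. It
takes at most seven syllables for each of $v_1$ and $v_2$, and afterwards it puts
back what it removed. It \emph{succeeds} if it makes $s$ or $t$ visible. A local
attempt takes constant time.

\begin{example}\label{eg:G2}
Let $m_{ab}=3$, $m_{ac}=2$ and $m_{bc}=6$. Case (2) occurs for the word
$w:=cbcbc\cdot abc\cdot bab\cdot c\cdot ba$, with $v_2=bab$ and $v_1=ba$. We have
\[ w\cdot cbcb=cbcbc\cdot aba\cdot cbc\cdot aba\cdot cbcb
   =c\cdot bcbcb\cdot a\cdot bcbcb\cdot a\cdot bcbcb \]
in $G$. Since $c$ commutes with the elements $a$ and $bcbcb$, the word
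$w\,cbcb\,c^{-1}$ is not geodesic. Its only critical subword in the sense of
\cite{BCHMR} is $bab$. The rightward sequence that starts there continues with
$acba$ and then arrives at $bcbcb$, without producing a cancellation.
\end{example}

\begin{procedure}\label{proc:expose}
Make a descent visible.

\smallskip\noindent
{\bf Input:} A geodesic word $w$, and $s\in S$.\\
{\bf Output:} Either {\bf fail}, or a word obtained from $w$ by two-generator
moves in which $s$ is visible.

\smallskip\noindent
Before returning, the procedure puts back everything that it has removed, as
modified by any moves.

\smallskip\noindent
{\bf Step 1:} Remove visible letters that commute with $s$, for as long as there
are any. If $s$ is now visible, return. If the word is empty, return {\bf fail}.
Otherwise choose a visible generator $t$. Put $X:=\{s,t\}$, and let $u$ be the
empty word.

\smallskip\noindent
{\bf Step 2:} If a letter with name in $X$ is visible, remove it and prefix it to
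$u$. If not, and a letter commuting with both $s$ and $t$ is visible, remove that
letter. If neither is possible, make a local attempt for $X$. Repeat this until a
local attempt does not succeed. Let $w'$ be the word that remains.

\smallskip\noindent
{\bf Step 3:} If $s$ is a descent of $u$, make $u$ end in $s^{\pm1}$ using
Lemma~\ref{lem:dihedral}(e), and return.

\smallskip\noindent
{\bf Step 4:} Let $r$ be the element of $X$ that is not the name of the first
letter of $u$. Apply the procedure to $w'$ and $r$; if it fails, return
{\bf fail}. Otherwise remove a visible letter $y$ with name $r$. If $s$ is a
descent of $yu$, make $yu$ end in $s^{\pm1}$ and return. If not, return
{\bf fail}.
\end{procedure}

\begin{proposition}\label{prop:expose}
Procedure~\ref{proc:expose} runs in linear time, and it returns {\bf fail} if and
only if $s$ is not a descent of $w$.
\end{proposition}
\begin{proof}
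Every successful local attempt is followed by the removal of a letter. So, apart
from its recursive call, the procedure takes time $O(1+k)$, where $k$ is the
number of letters that it removes in Steps 1 and 2. There is at most one
recursive call. It is made on a word that is shorter by $k$, and then $k\geq1$.
This gives the time bound.

If the procedure does not fail, then it has made $s$ visible, so $s$ is a descent.
Conversely, suppose that $s$ is a descent and that Step 4 is reached. By (R2), $s$
is a descent of $w'u$, and hence of $(w'u)_X=w'_Xu$. It is not a descent of $u$,
so $w'_X\neq1$. The last local attempt did not succeed, so by
Lemma~\ref{lem:hidden} the word $w'$ admits neither $st$ nor $ts$. Hence $w'_X$ is
a positive power of a single letter $y$. By Lemma~\ref{lem:dihedral}(d), $s$ is a
descent of $yu$, and $y$ is not the first letter of $u$. So $y$ has name $r$. By
induction on length the recursive call makes $y$ visible, and the procedure
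succeeds.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X\subseteq S$; for the word problem we take $X=\emptyset$. Fix the data given
by Theorem~\ref{thm:OAI}. A word of length $n$ representing $g$ acts as a sequence
of $O(n)$ functors $T_i^{\pm1}$, all with $i\notin I_0$. For each $f\in I_0$, we run
Procedure~\ref{proc:layers} to find the dimension vectors of the layers of $gP_f$.

By Lemma~\ref{lem:twist}(i), $T_i^{\pm1}$ does not change the composition factors
$P_j\{d\}$ of any layer when $j\neq i$. So $P_f$ is a composition factor of
$H^0(gP_f)$. Hence $gP_f\cong P_f$ if and only if the layers have total length $1$.
By Theorem~\ref{thm:OAI}, this holds for all $f\in I_0$ if and only if $g\in G_X$.
The bound on the running time is Proposition~\ref{prop:layers}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geo}]
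Assume (i), and take two geodesics for the same element. By
Proposition~\ref{prop:expose}, two-generator moves make the first end in a letter
with the same name as the last letter of the second. By
Proposition~\ref{prop:model} and Lemma~\ref{lem:dihedral}(a), these two letters
are equal. So (ii) follows by induction on length.

To reduce an arbitrary word, read it from the left, keeping a geodesic $w$ for the
prefix read so far. When the next letter is $x$, apply
Procedure~\ref{proc:expose} to $w$ and the name of $x$. If this makes $x^{-1}$
visible, cancel it against $x$. Otherwise $wx$ is geodesic. Each letter costs
linear time, so the total time is quadratic.

Assume (ii), and let $wx$ be the shortest non-geodesic prefix of some word. Then
$w$ is geodesic and equals a geodesic ending in $x^{-1}$. So two-generator moves
lead to a free reduction, and (iii) follows by induction on length.

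Finally, suppose that (i) fails, and take $u$ and $v$ as in
Example~\ref{eg:stuck}. Let $\mathcal W$ be the set of words
\[ u'\cdot b\,a^2b^2\cdot\mu\cdot b^{-2}c^{-2}b^{-1}\cdot u''^{-1}, \]
where $\mu$ is $ac^{-1}$ or $c^{-1}a$, and $u',u''$ are words obtained from $u$ by
applying defining relations. As $u'ac$ and $u''ac$ are reduced expressions in the
Coxeter group, both $u'$ and $u''$ end in $b$. So every word in $\mathcal W$ is
freely reduced. We check that $\mathcal W$ is closed under two-generator moves.

A move on a positive subword produces a positive word, since it preserves both
the length and the exponent sum. It is therefore a composite of defining
relations \cite{BS}. Now $u'$ ends in $b$ and is followed by $b$, and the only
positive alternating subwords with two or more letters that are not inside $u'$
are $ab$ and $ba$. So a defining relation can only be applied inside $u'$. In the
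same way, a move on a negative subword can change only $u''$.

The two-generator subwords that contain letters of both signs are $\mu$ and, when
$\mu=c^{-1}a$, the words $bc^{-1}$, $b^2c^{-1}$, $ab^{-1}$ and $ab^{-2}$. A move on
$\mu$ stays within $\mathcal W$. The other four words have $p+n=2$ and involve a
pair with $m\geq3$, so each is the only geodesic for its element.

Hence the non-geodesic word $uvu^{-1}\in\mathcal W$ can never be shortened, and
(iii) fails.
\end{proof}

\end{document}
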